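\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=\upshape(\roman*)}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Obstacle problems associated with L\'evy operators]{Optimal regularity and free boundaries for obstacle problems associated with L\'evy operators}
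\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem
$$\min\{g-Af,\,f-\varphi\}=0\quad\text{in $U$}$$
for the generator $A$ of a L\'evy process $(X_t)_{t\ge0}$ of order $\alpha\in(0,2)$ which jumps into every half-space. The L\'evy measure may be singular, and it need not be symmetric or homogeneous. We determine the optimal interior modulus of continuity of $\nabla f$. It is an explicit function of the probabilities $\PP(e\cdot X_t<0)$, and it equals $r^{\alpha/2}$ in the symmetric case. The free boundary is of class $C^{1+\eps}$ near each non-degenerate point. For the optimal stopping problem in $\R^d$ we show that, for almost every vertical translate of the obstacle, the degenerate points have zero $(d-2)$-dimensional measure. In the plane there are thus generically no such points.
\end{abstract}
\maketitle

\section{Introduction}

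Consider a L\'evy process $(X_t)_{t\ge0}$ in $\R^d$ with characteristic exponent $\psi$, L\'evy measure $\nu$ and generator $A$. Given a reward $\varphi$ and a discount rate $q>0$, the value function $f(x)=\sup_\tau\E e^{-q\tau}\varphi(x+X_\tau)$ of the optimal stopping problem solves the obstacle problem
\begin{equation}\label{obstacle}
\min\{g-Af,\,f-\varphi\}=0\quad\text{in $U$}
\end{equation}
with $U=\R^d$ and $g=qf$. We ask how smooth the solutions to \eqref{obstacle} are inside an open set $U$, and what the \emph{free boundary} $U\cap\partial\{f>\varphi\}$ looks like.

If there is no obstacle, the first question has an answer in great generality. Ros-Oton \& Serra \cite{RS} treated all non-degenerate symmetric stable operators, and K\"uhn \cite{K} proved that solutions to $Af=g$ satisfy
\begin{equation}\label{schauder}
\|f\|_{C_b^{\kappa+\alpha}(U_\delta)}\le C_\delta\big(\|f\|_{C_b^\kappa(\R^d)}+\|g\|_{C_b^\kappa(U)}\big),\qquad U_\delta:=\{x\in U;\,d(x,U^c)>\delta\},
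\end{equation}
for a class of operators of order $\alpha$ in which $\nu$ need not be symmetric or have a density.

The theory of \eqref{obstacle} has so far required much more structure. For the Laplacian we refer to Caffarelli \cite{C}. For the fractional Laplacian, Silvestre \cite{Sil} and Caffarelli, Salsa \& Silvestre \cite{CSS} showed that the optimal regularity is $C^{1+\alpha/2}$ and that the free boundary is $C^{1+\eps}$ near regular points. Caffarelli, Ros-Oton \& Serra \cite{CRS} and Figalli, Ros-Oton \& Serra \cite{FRS23} extended this to symmetric homogeneous L\'evy densities comparable to $|y|^{-d-\alpha}$. The closest results to ours are due to Ros-Oton \& Weidner. They treat symmetric densities which are either homogeneous and $p$-integrable on the sphere with $p>d/\alpha$ \cite{RW1}, or comparable to $|y|^{-d-\alpha}$ \cite{RW2}. Local problems with regular kernels are studied in \cite{RTW}, and the half-Laplacian with a drift in \cite{FR18}. For the linear Dirichlet problem, Grube \& Ros-Oton \cite{GR} recently obtained the optimal boundary regularity for all symmetric operators with $\psi(\xi)\asymp|\xi|^\alpha$.

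To our knowledge, three problems have remained open; see \cite[Chapter 4]{FR24} for an account of the field. The first concerns singular L\'evy measures, already for $A=-\sum_i(-\partial_i^2)^{\alpha/2}$. Such measures appear whenever the coordinates of the process are independent. The second concerns general non-symmetric L\'evy measures. The third is the size of the set where the free boundary is not regular. This set is known to be small for generic data in the case of the Laplacian \cite{Mo,FRS20} and of the fractional Laplacian \cite{FR21,CC}, but the proofs use monotonicity formulas which are not available for general L\'evy operators.

We address all three problems under the following conditions, in which $\alpha\in(0,2)$ and $\Lambda\ge1$.
\begin{enumerate}[label=\upshape(H\arabic*)]
\item $|\psi(\xi)|\le\Lambda(1+|\xi|^\alpha)$ for all $\xi\in\R^d$.
\item $\nu(\{y;\,y\cdot e\ge r\})\ge\Lambda^{-1}r^{-\alpha}$ for all unit vectors $e$ and all $0<r\le1/\Lambda$.
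\end{enumerate}

\begin{rem}\label{rem-H}
\begin{enumerate}
\item If $\nu$ is symmetric and (H1) holds, then (H2) follows from the bound $\re\psi(\xi)\ge c|\xi|^\alpha$ for large $|\xi|$. Indeed, $\int_{|y\cdot e|<r}|y\cdot e|^2\,\nu(dy)\le Cr^2\re\psi(e/r)$, and so
\[c(Lr)^{-\alpha}\le\re\psi(e/(Lr))\le CL^{-2}r^{-\alpha}+2\nu(\{|y\cdot e|\ge r\})\]
for small $r$. It remains to fix a large $L$. In particular, every symmetric process with $\psi(\xi)\asymp|\xi|^\alpha$ as $|\xi|\to\infty$ is covered.
\item Some two-sided condition like (H2) is needed for $f$ to be differentiable. If $(X_t)_{t\ge0}$ is a stable subordinator and $\varphi$ is decreasing, then the value function is $\max\{\varphi,0\}$.
\end{enumerate}
\end{rem}

For unit vectors $e$ and $r\in(0,1]$ we define
\begin{equation}\label{def-v}
v_e(r):=\exp\Big(-\int_{r^\alpha}^1\PP(e\cdot X_t<0)\,\frac{dt}{t}\Big),\qquad \omega(r):=\sup_{|e|=1}v_e(r).
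\end{equation}
We will see that there is always an exponent $\gamma<\min\{1,\alpha\}$ such that
\begin{equation}\label{def-gamma}
v_e(R)\le C(R/r)^\gamma v_e(r),\qquad 0<r\le R\le1,\ |e|=1.
\end{equation}
We fix any such $\gamma$. Since $v_e(r)v_{-e}(r)=r^\alpha$, we have $\gamma\ge\alpha/2$. For symmetric processes $v_e(r)=\omega(r)=r^{\alpha/2}$, and we can take $\gamma=\alpha/2$. Our first result is the counterpart of \eqref{schauder} for the obstacle problem.

\begin{thm}\label{main-1}
Assume \textup{(H1), (H2)}. Let $\gamma<\beta<\min\{1,\alpha\}$ and define $\kappa\in(0,1)$ by $\kappa+\alpha=1+\beta$. Let $f\in C_b^\kappa(\R^d)$ be a weak solution to \eqref{obstacle} with $g\in C_b^\kappa(U)$ and $\varphi\in C_b^{\kappa+\alpha}(\R^d)$. Then $f\in C^1(U)$, and for each $\delta>0$
\begin{equation}\label{main-est}
|\nabla f(x)|+\frac{|\nabla f(x)-\nabla f(y)|}{\omega(|x-y|)}\le C_\delta\big(\|f\|_{C_b^\kappa(\R^d)}+\|g\|_{C_b^\kappa(U)}+\|\varphi\|_{C_b^{\kappa+\alpha}(\R^d)}\big)
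\end{equation}
for all $x,y\in U_\delta$ with $0<|x-y|\le1$, where $C_\delta$ is independent of $f,g,\varphi$.

The modulus $\omega$ is optimal for every process satisfying \textup{(H1), (H2)}: if \eqref{main-est} holds with a function $\tilde\omega$ in place of $\omega$, then $\omega\le C\tilde\omega$ near $0$.
\end{thm}

The second result describes the free boundary.

\begin{thm}\label{main-2}
In the setting of Theorem~\ref{main-1}, each free boundary point $x_0$ is of exactly one of the following types.
\begin{enumerate}
\item \emph{Degenerate:} $|\nabla(f-\varphi)(x)|=O(|x-x_0|^\beta)$ as $x\to x_0$.
\item \emph{Regular:} near $x_0$, the set $\{f>\varphi\}$ is the region above the graph of a $C^{1+\beta-\gamma}$ function in suitable coordinates. If $n$ is its inner normal at $x_0$, then $(f-\varphi)(x_0+rn)\asymp r\,v_n(r)$ as $r\to0$.
\end{enumerate}
\end{thm}

The third result says that degenerate points are exceptional. We write $\HH^s$ for the $s$-dimensional Hausdorff measure.

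\begin{thm}\label{main-3}
Assume \textup{(H1), (H2)}. Let $q>0$ and $\varphi\in C_b^4(\R^d)$, and set
\[f_\lambda(x):=\sup_\tau\E\big[e^{-q\tau}(\varphi(x+X_\tau)-\lambda)\big],\qquad\lambda\in\R.\]
For almost every $\lambda$, the free boundary $\partial\{f_\lambda>\varphi-\lambda\}$ has locally finite $\HH^{d-1}$-measure, and its set of degenerate points is empty if $d\le2$ and is $\HH^{d-2}$-null if $d\ge3$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item As in \cite{CRS,FRS23}, we blow up at a free boundary point and classify the convex limits. There the classification rests on a boundary Harnack inequality. In our class even the interior Harnack inequality fails. We replace it by a sliding argument for finite differences along a suitable sequence of large scales (Proposition~\ref{classif}). The tool for this is Lemma~\ref{positivity}, a version of an almost-positivity lemma from \cite{CRS}.
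\item The truncation in Lemma~\ref{reduction} follows \cite{K}. The use of tangential differences in Lemma~\ref{liouville} is taken from \cite{RS}. Renewal functions were used as barriers in \cite{BGR}.
\item For Theorem~\ref{main-3} we use that the stopping regions are the superlevel sets of the Gittins index \cite{Gi,EK}. This index turns out to be semiconcave, and degenerate points are among its critical points. We conclude with a Sard-type argument as in Bates \cite{Ba}. For the fractional Laplacian itself, \cite{CC} gives a smaller bound on the dimension.
\item We do not treat $\alpha=2$, or operators which have different orders in different directions as in \cite[Example 4.5]{K}.
\end{enumerate}
\end{rem}

Section~\ref{sec-def} fixes the notation and states two lemmas on L\'evy processes, which are proved in the appendix. The theorems are proved in Section~\ref{sec-p}. Section~\ref{sec-ex} contains examples, among them the American basket put.

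\section{Definitions}\label{sec-def}

We write $B_r:=B(0,r)$, $\br{x}:=\max\{1,|x|\}$ and $\Delta_hz:=z(\cdot+h)-z$. The letter $e$ denotes a unit vector, except in exponentials. For non-integer $\theta>0$, $C_b^\theta(U)$ is the usual space of bounded H\"older functions, and $[\,\cdot\,]_{\theta,U}$ is the H\"older seminorm if $\theta<1$. Bounds on gradients of Lipschitz functions are meant almost everywhere.

\emph{L\'evy operators:} We have $\E e^{i\xi\cdot X_t}=e^{-t\psi(\xi)}$ and $P_tz(x):=\E z(x+X_t)$; see \cite{Sa} for background. Condition (H1) excludes a Gaussian part, so that
\[Az(x)=b\cdot\nabla z(x)+\int\big(\Delta_yz(x)-\nabla z(x)\cdot y\,1_{\{|y|<1\}}\big)\,\nu(dy),\qquad z\in C_b^2(\R^d).\]
Let $A^*$ be the generator of $(-X_t)_{t\ge0}$. Equations and inequalities are understood weakly: $Az\le g$ in $G$ means $\int zA^*\zeta\,dx\le\int g\zeta\,dx$ for all $0\le\zeta\in C_c^\infty(G)$. The mollifications of $z$ and $g$ then satisfy the inequality pointwise on a slightly smaller set. A function $f\in C_b(\R^d)$ is a \emph{weak solution} to \eqref{obstacle} if
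\[f\ge\varphi\ \text{ in }U,\qquad Af\le g\ \text{ in }U,\qquad Af=g\ \text{ in }U\cap\{f>\varphi\}.\]

\emph{Optimal stopping:} Stopping times may be infinite, in which case the reward is $0$. If $\varphi$ is bounded and Lipschitz, then so is $f(x)=\sup_\tau\E e^{-q\tau}\varphi(x+X_\tau)$. The process $e^{-qt}f(x+X_t)$ is a supermartingale, and it is a martingale until $x+X_t$ enters $\{f=\varphi\}$, see \cite[Chapter I]{PS}. Hence $e^{-qt}P_tf\le f$, and $e^{-qt}P_tf-f=o(t)$ locally uniformly in $\{f>\varphi\}$. So $f$ is a weak solution to \eqref{obstacle} with $g=qf$.

\emph{A scale invariant class:} Let $\LL$ be the set of L\'evy generators for which $|\psi(\xi)|\le\Lambda|\xi|^\alpha$ for all $\xi$ and the inequality in (H2) holds for all $r>0$. This class is invariant under rotations. If $A\in\LL$, then the operator $A^{(r)}$ with exponent $r^\alpha\psi(\xi/r)$ is in $\LL$, and $A^{(r)}(z(r\,\cdot))=r^\alpha(Az)(r\,\cdot)$. We write $A_k\to A$ if the exponents converge locally uniformly. The constants in the next two lemmas are uniform in $A\in\LL$.

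\begin{lem}\label{basic}
Let $A\in\LL$.
\begin{enumerate}
\item $\|A\zeta\|_\infty\le C\|\zeta\|_{C_b^2}$, $\nu(\{|y|\ge r\})\le Cr^{-\alpha}$ and $\PP(\sup_{s\le t}|X_s|\ge r)\le Ctr^{-\alpha}$.
\item There is $K\ge1$ such that the sets $S(e,r):=\{y;\,y\cdot e\ge r,\ |y|\le Kr\}$ satisfy $\nu(S(e,r))\ge cr^{-\alpha}$. Moreover, $\re\psi(\xi)\ge c|\xi|^\alpha$.
\item $X_t$ has a smooth density $p_t$, and $\int_{|y|\ge r}|\nabla^jp_t|\,dy\le Ct^{-j/\alpha}\min\{1,tr^{-\alpha}\}$ for $j=1,2$.
\item Every sequence in $\LL$ has a subsequence which converges in $\LL$. If $A_k\to A$, $z_k\to z$ pointwise and $|z_k|\le C\br{x}^\sigma$ with $\sigma<\alpha$, then $A_kz_k\to Az$ as distributions.
\item If $\kappa\in(0,1)$ and $\kappa+\alpha\in(1,2)$, then $A\colon C_b^{\kappa+\alpha}\to C_b^\kappa$ and $\int_0^\infty e^{-t}P_t\,dt\colon C_b^\kappa\to C_b^{\kappa+\alpha}$ are bounded.
\end{enumerate}
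\end{lem}

\begin{lem}\label{profile}
There are $0<\gamma_0\le\gamma_1<\min\{1,\alpha\}$ with the following property. For each $A\in\LL$ and each $e$ there is a continuous, non-decreasing function $V_e$ on $\R$ which vanishes on $(-\infty,0]$, is subadditive on $[0,\infty)$ and has $V_e(1)=1$, such that
\begin{enumerate}
\item $z(x):=V_e(x\cdot e)$ solves $Az=0$ in $\{x\cdot e>0\}$;
\item $C^{-1}v_e\le V_e\le Cv_e$ on $(0,1]$;
\item $C^{-1}(R/r)^{\gamma_0}\le V_e(R)/V_e(r)\le C(R/r)^{\gamma_1}$ for $0<r\le R<\infty$.
\end{enumerate}
\end{lem}

We call $V_e$ the \emph{profile} of $A$ in direction $e$. It is a renewal function, and the profile of $A^{(r)}$ is $V_e(r\,\cdot)/V_e(r)$.

\section{Proofs}\label{sec-p}

We first modify the large jumps. Let $A$ satisfy (H1), (H2). Let $\tilde A$ be the operator obtained by replacing the restriction of $\nu$ to $\{|y|\ge1\}$ by
\[1_{\{|y|\ge1\}}|y|^{-d-\alpha}\,dy+|b|\,\delta_{-b/|b|},\]
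where the atom is omitted if $b=0$. The atom cancels the linear term of the exponent at $\xi=0$. Therefore $\tilde A\in\LL$, after enlarging $\Lambda$. The operator $A-\tilde A$ is convolution with a finite signed measure, so it is bounded on $C_b^\kappa(\R^d)$. The probabilities $\PP(e\cdot X_t<0)$ change by $O(t)$, so $v_e$ changes by a bounded factor. In particular, Lemma~\ref{profile} gives \eqref{def-gamma} with $\gamma=\gamma_1$. Replacing $g$ by $g+(\tilde A-A)f$, we see that it is enough to prove Theorems~\ref{main-1} and \ref{main-2} for $A\in\LL$.

Fix $\sigma$ with $\max\{\beta,\gamma_1\}<\sigma<\min\{1,\alpha\}$ and set
\[\|z\|_*:=\|\br{x}^{-\sigma}z\|_{L^\infty(\R^d)},\qquad C_*:=\{z\in C(\R^d);\,\|z\|_*<\infty\}.\]
We begin with five lemmas on linear equations. In all of them $A\in\LL$, and the constants are uniform in $A$. The first is a form of \cite[Theorem 1.2]{K}; we include a proof because we need this uniformity.

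\begin{lem}\label{interior}
Let $0<\theta<\min\{1,\alpha\}$. If $\|z\|_*\le1$ and $|Az|\le1$ in $B_2$, then $[z]_{\theta,B_1}\le C$, after modifying $z$ on a null set.
\end{lem}

\begin{proof}
We mollify $z$ and multiply it by a cut-off function which equals $1$ on $B_3$. So we may assume that $z\in C_c^\infty(\R^d)$, $|z|\le C$, and $|Az|\le C$ in $B_{7/4}$. Dynkin's formula and Lemma~\ref{basic}(i) give $|P_tz-z|\le Ct$ on $B_{3/2}$. The function $z_t:=P_{2t}z-P_tz=P_t(P_tz-z)$ therefore satisfies $|z_t|\le Ct$ and, by Lemma~\ref{basic}(iii), $|\nabla z_t|\le Ct^{1-1/\alpha}$ on $B_1$. Hence $[z_t]_{\theta,B_1}\le Ct^{1-\theta/\alpha}$. The claim follows from $z=P_1z-\sum_{j\ge1}z_{2^{-j}}$.
\end{proof}

\begin{lem}\label{minimum}
Let $z\in C_*$, let $G$ be open, and let $q,m\ge0$.
\begin{enumerate}
\item If $Az\le g$ in $G$ with $g$ continuous, and $z$ has a local minimum at $x_0\in G$, then $\int\Delta_yz(x_0)\,\nu(dy)\le g(x_0)$.
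\item If $G$ is bounded, $q>0$, $Az\le qz$ in $G$ and $z\ge-m$ on $G^c$, then $z\ge-m$.
\item If $G$ is connected, $z\ge0$ on $\R^d$ and $Az\le qz$ in $G$, then $z>0$ on $G$ or $z\equiv0$ on $G$.
\item If $Az\ge-m$ in $G\cap\{z>0\}$, then $Az^+\ge-m$ in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_\eps$ denote mollifications of $z$.

(i) We can make the minimum strict by adding $|x-x_0|^2/(1+|x-x_0|^2)$, which changes both sides of the claim by the same amount. Then $z_\eps$ attains its minimum over a fixed small ball at a point $x_\eps$, and $x_\eps\to x_0$. There $\int\Delta_yz_\eps(x_\eps)\,\nu(dy)=Az_\eps(x_\eps)\le g_\eps(x_\eps)$. Now apply Fatou's lemma.

(ii) Otherwise $z$ has a negative global minimum in $G$, which contradicts (i).

(iii) Otherwise there is an open ball $B\subseteq\{z>0\}$ with a zero $x_0\in G\cap\partial B$. If $e$ is the inner normal, then $x_0+S(e,r)\subseteq B$ for small $r$. Thus $\int z(x_0+y)\,\nu(dy)>0$, which contradicts (i).

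(iv) Let $\Phi$ be smooth and convex, with $0\le\Phi'\le1$ and $\Phi=0$ near $(-\infty,0]$. On a compact subset of $G$ we have $A\Phi(z_\eps)\ge\Phi'(z_\eps)Az_\eps\ge-m$ for small $\eps$. Let $\eps\to0$ and then $\Phi(s)\to s^+$.
\end{proof}

The next lemma takes the place of the boundary Harnack inequality.

\begin{lem}\label{positivity}
For each $R\ge1$ there is $C_R$ such that the following holds for all $z\in C_*$ and all open sets $G\subseteq B_{2R}$.
\begin{enumerate}
\item Let $\eps>0$. Assume that $Az\le\eps$ in $G$, $z\ge0$ on $B_{2R}\setminus G$, $z\ge-\eps\br{x}^\sigma$ on $\R^d$, and
\begin{equation}\label{gain}
\int z^+(x+y)\,\nu(dy)>C_R\,\eps,\qquad x\in G.
\end{equation}
Then $z\ge0$ on $B_R$.
\item Let $\eta,\delta\ge0$. Assume that $G\subseteq\{x\cdot e>-\delta\}$, $\|z\|_*\le1$, $Az\ge-1$ in $G$, and $z\le\eta$ on $B_{2R}\setminus G$. Then $z\le\eta+C_RV_e(x\cdot e+\delta)$ on $B_R$.
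\end{enumerate}
\end{lem}

We will always verify \eqref{gain} through a lower bound for $z$ on a set of the form $x+S(e,r)$.

\begin{proof}
(i) Suppose that $z(x_1)<0$ for some $x_1\in B_R$. Pick $\zeta\in C_b^2(\R^d)$ with $0=\zeta(0)\le\zeta\le1$ and $\zeta=1$ outside $B_{1/2}$. Set $Z:=z+(2R)^\sigma\eps\,\zeta(\cdot-x_1)$. Then $Z\ge0$ on $B_{2R}\setminus B(x_1,\frac12)$, so $Z$ attains its negative minimum over $B_{2R}$ at some $x_0\in G\cap B(x_1,\frac12)$. We have $\Delta_yZ(x_0)\ge z(x_0+y)$ for all $y$, and $\Delta_yZ(x_0)\ge0$ for $|y|\le\frac12$. Therefore
\[\Delta_yZ(x_0)\ge z^+(x_0+y)-\eps\br{x_0+y}^\sigma1_{\{|y|>1/2\}}.\]
As $\sigma<\alpha$, Lemma~\ref{minimum}(i) bounds the integral in \eqref{gain} at $x_0$ by a constant times $\eps$. This is a contradiction if $C_R$ is large.

(ii) For $L>0$ let $Z:=LV_e(x\cdot e+\delta)+\eta-z$. If $x\in B_{2R}$, then $Z\ge L-C(R)$ on $x+S(e,2R+1)$. So (i) applies to $Z$ with $\eps=1$ once $L$ is large.
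\end{proof}

\begin{lem}\label{liouville}
If $z\in C_*$ vanishes on $\{x\cdot e\le0\}$ and $Az=0$ in $\{x\cdot e>0\}$, then $z=aV_e(x\cdot e)$ for some $a\in\R$.
\end{lem}

\begin{proof}
Let $\|z\|_*\le1$ and $x,y\in B_1$. Lemma~\ref{positivity}(ii) gives $|z(x)|\le C(x\cdot e)_+^{\gamma_0}$. Lemma~\ref{interior}, rescaled, gives $|z(x)-z(y)|\le C(|x-y|/(x\cdot e))^{\gamma_0}$ if $|x-y|<(x\cdot e)/2$. Distinguishing whether $x\cdot e>4|x-y|^{1/2}$ or not, we get $[z]_{\theta,B_1}\le C$ with $\theta:=\gamma_0/2$. By scaling, a bound $|z|\le C\br{x}^s$ with $s\in[0,\sigma]$ implies $[z]_{\theta,B_R}\le CR^{s-\theta}$ for $R\ge1$.

Hence $z=0$ if $s<\theta$. If $s\ge\theta$ and $h\perp e$, then $\Delta_hz$ satisfies the hypotheses of the lemma and has growth exponent $s-\theta$. It follows that $\Delta_h^kz=0$ for some $k$. So $j\mapsto z(x+jh)$ is a polynomial on $\mathbb Z$, and it is constant because $\sigma<1$. Thus $z(x)=Z(x\cdot e)$.

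Next we show that $Z\ge0$ on $[0,1]$ implies $Z\ge0$. The function $z_1:=z-z(\cdot-e)$ is non-negative on $\{x\cdot e\le1\}$ and solves $Az_1=0$ in $\{x\cdot e>1\}$. By Lemma~\ref{interior} with an exponent larger than $\sigma$, and by scaling, $z_1\to0$ as $x\cdot e\to\infty$. If $z_1$ took a negative value, it would have a negative global minimum. This contradicts Lemma~\ref{minimum}(i), since $\nu$ charges every half-space. So $Z(s)\ge Z(s-1)$ for all $s$, and $Z\ge0$.

Finally, $a:=\inf_{(0,1]}Z/V_e$ is finite by Lemma~\ref{positivity}(ii). The previous paragraph, applied to $z_2:=z-aV_e(x\cdot e)$, shows that $z_2\ge0$. If $z_2\not\equiv0$, then $z_2>0$ on $\{x\cdot e>0\}$ by Lemma~\ref{minimum}(iii). Then Lemma~\ref{positivity}(i) gives $z_2-\eps V_e(x\cdot e)\ge0$ on $B_2$ for small $\eps>0$, which contradicts the choice of $a$.
\end{proof}

Profiles are equicontinuous, because $|V_e(s)-V_e(s')|\le V_e(|s-s'|)$. So Lemmas~\ref{basic}(iv) and \ref{liouville} show the following: if $A_k\to A$, then the profiles $V_e(x\cdot e)$ converge locally uniformly. As $\gamma_1<\sigma$, they also converge in $\|\cdot\|_*$.

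\begin{lem}\label{approx}
For each $\eps>0$ there is $\delta\in(0,1)$ with the following property. Let $G$ be open with $B_{1/\delta}\cap\{x\cdot e>\delta\}\subseteq G\subseteq\{x\cdot e>-\delta\}$. If $z\in C_*$ satisfies
\[\|z\|_*\le1,\qquad|Az|\le\delta\ \text{ in }G,\qquad|z|\le\delta\ \text{ on }B_{1/\delta}\setminus G,\]
then $|z-aV_e(x\cdot e)|\le\eps$ on $B_1$ for some $a\in[-1,1]$.
\end{lem}

\begin{proof}
Suppose that there are counterexamples $A_k,z_k$ with $\delta_k\to0$. We may assume that $e$ is fixed and $A_k\to A$. By Lemma~\ref{positivity}(ii), $|z_k|\le\delta_k+C(R)(x\cdot e+\delta_k)_+^{\gamma_0}$ on $B_R$ for large $k$. Together with Lemma~\ref{interior}, this shows that a subsequence converges locally uniformly. By Lemma~\ref{liouville} the limit is $aV_e(x\cdot e)$, and evaluation at $x=e$ gives $|a|\le1$. Since the profiles converge, we have a contradiction.
\end{proof}

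We turn to the obstacle problem. The main step is the classification of convex solutions in the whole space.

\begin{prop}\label{classif}
Let $A\in\LL$. Let $w\not\equiv0$ be convex, with $w\ge0=w(0)$ and $|\nabla w|\le C\br{x}^\beta$. Assume that $A\Delta_hw\le0$ in $\{w>0\}$ for all $h\in\R^d$. Then $w\in C^1(\R^d)$ and $\nabla w(x)=aV_e(x\cdot e-s_0)\,e$ for some $a>0$, $s_0\ge0$ and $e$.
\end{prop}

\begin{proof}
Let $\Sigma:=\{w=0\}$, and let $\KK:=\bigcap_{R>0}R^{-1}\Sigma$ be its recession cone. This is a closed convex cone, and $\KK\ne\R^d$. By convexity, $\Delta_hw\ge0$ on $\R^d$ for all $h\in-\KK$.

\textbf{Step 1: Blow-down.} Set $N(R):=\|\nabla w\|_{L^\infty(B_R)}$. Choose $R_k\ge k$ with $R_k^{-\beta}N(R_k)\ge\frac12\sup_{R\ge k}R^{-\beta}N(R)$. The functions $w_k:=w(R_k\,\cdot)/(R_kN(R_k))$ satisfy $|\nabla w_k|\le2\br{x}^\beta$ and, by convexity, $\sup_{B_2}w_k\ge1$. They satisfy the hypotheses for $A_k:=A^{(R_k)}$. Along a subsequence, $A_k\to\bar A$ and $w_k\to\bar w$ locally uniformly. The limit is convex, $\bar w\ge0$, $\bar w\not\equiv0$, and $\bar w=0$ on $\KK$. The sets $R_k^{-1}\Sigma$ decrease to $\KK$, so
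\begin{equation}\label{limit-ineq}
\bar A\Delta_h\bar w\le0\quad\text{in }\KK^c\quad\text{for all }h\in\R^d.
\end{equation}

\textbf{Step 2: $\KK$ has interior points.} Otherwise $\KK$ lies in a hyperplane $H$. Fix $h$ and let $z:=\Delta_h\bar w=-(\Delta_{-h}\bar w)(\cdot+h)$. By \eqref{limit-ineq}, $\bar Az=0$ outside $H\cup(H-h)$. Given $\zeta\in C_c^\infty(\R^d)$, we multiply it by cut-off functions to obtain $\zeta_\eps$ with $\zeta_\eps=\zeta$ near the two hyperplanes, $\|\zeta_\eps\|_{L^1}\le C\eps$ and $\|\nabla\zeta_\eps\|_{L^1}\le C$. Then
\[\int z\bar A^*\zeta\,dx=\int z\bar A^*\zeta_\eps\,dx=\bar AF_\eps(0),\qquad F_\eps(y):=\int z(x+y)\zeta_\eps(x)\,dx.\]
We have $|F_\eps|\le C\eps\br{y}^\beta$. As $z$ is locally Lipschitz, $|\nabla F_\eps|\le C\eps$ and $|\nabla^2F_\eps|\le C$ on $B_1$. Hence
\[|\bar AF_\eps(0)|\le C\eps+C\int_{|y|<1}\min\{|y|^2,\eps|y|\}\,\bar\nu(dy)\to0.\]
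So $\bar Az=0$ in $\R^d$. By Lemma~\ref{interior} with $\theta>\sigma$ and scaling, $z$ is constant. Since $h$ was arbitrary, $\bar w$ is linear. As $\bar w\ge0$, this means $\bar w\equiv0$, a contradiction.

\textbf{Step 3: $\KK$ is a half-space.} Suppose not. Then $\partial\KK$ is not contained in a hyperplane, so it spans $\R^d$. A convex function which is periodic with respect to a basis is constant. Hence there is $h_1\in-\partial\KK$ with $|h_1|=\frac12$ such that $\bar z:=\Delta_{h_1}\bar w\ge0$ is positive at some point $x$. Then $\bar w(x+h_1)>0$, so $x+h_1\in\KK^c$, and $\bar z(x+h_1)\ge\bar z(x)>0$ by convexity. The set $\KK^c$ is star-shaped about any interior point of $-\KK$. By \eqref{limit-ineq} and Lemma~\ref{minimum}(iii), $\bar z>0$ on $\KK^c$. So there is $m>0$ such that $\bar z\ge2m$ on the compact set
\[F:=\{x;\,d(x,\KK)\ge1,\ |x|\le K+2\}.\]

Let $|h-h_1|\le\eps$ with $\eps>0$ small, and let $k$ be large. The function $z:=\Delta_hw_k$ satisfies
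\[z\ge m\ \text{ on }F,\qquad z\ge\Delta_{h_1}w_k-C\eps\br{x}^\beta\ge-C\eps\br{x}^\beta\ \text{ on }\R^d.\]
Moreover, $A_kz\le0$ in $\{w_k>0\}$ and $z\ge0$ on $\{w_k=0\}$. If $x\in B_2$ and $w_k(x)>0$, then $x\notin\KK$. So there is $e$ with $x\cdot e\ge0$ and $\KK\subseteq\{y\cdot e\le0\}$, and therefore $x+S(e,1)\subseteq F$. Thus Lemma~\ref{positivity}(i) applies if $\eps$ is small, independently of $k$, and gives $z\ge0$ on $B_1$. In particular $w_k(-h)\le w_k(0)=0$, that is, $-R_kh\in\Sigma$ for all large $k$. Hence $-h\in\KK$ whenever $|h-h_1|\le\eps$. This contradicts $-h_1\in\partial\KK$.

\textbf{Conclusion of the proof:} Write $\KK=\{x\cdot e\le0\}$. Then $w$ is a non-decreasing function of $x\cdot e$, and $\Sigma=\{x\cdot e\le s_0\}$ with $s_0\ge0$. Taking $h=\pm te$ and letting $t\to0$, we get $A\partial_ew=0$ in $\Sigma^c$. So $\partial_ew$ is continuous there by Lemma~\ref{interior}. Lemma~\ref{positivity}(ii), applied to a translate of $-t^{-1}\Delta_{-te}w$, shows that $0\le\partial_ew\le CV_e(x\cdot e-s_0)$ near $\partial\Sigma$. Hence $\partial_ew\in C_*$, and Lemma~\ref{liouville} completes the proof.
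\end{proof}

The solutions we deal with satisfy the hypotheses of Proposition~\ref{classif} up to an error $\eta>0$, in the following sense. For all $x,h\in\R^d$ and $t\in[0,1]$,
\begin{equation}\label{almost}
\begin{gathered}
w(x+th)\le(1-t)w(x)+tw(x+h)+\eta t|h|^{1+\beta},\\
A\Delta_hw\le\eta|h|^\kappa\quad\text{in }\{w>0\}.
\end{gathered}
\end{equation}
At points of differentiability the first inequality implies
\begin{equation}\label{subgrad}
\nabla w(x)\cdot h\le\Delta_hw(x)+\eta|h|^{1+\beta}.
\end{equation}
We also note a consequence of monotonicity. Let $w\ge0$ be continuous with $0\in\partial\{w>0\}$, and let $H\subseteq B_R$ be open. Then
\begin{equation}\label{cone}
\Delta_hw\ge0\text{ on }B_R\text{ for all }h\in H\quad\Longrightarrow\quad w=0\text{ on }-H\ \text{ and }\ w>0\text{ on }H.
\end{equation}
Indeed, $w(-h)\le w(0)$, and $w(h)\ge w(x)$ for all $x$ close to $0$.

\begin{prop}\label{flat}
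For all $C_1\ge1$ and $\eps>0$ there is $\eta>0$ with the following property. Let $A\in\LL$, and let $w\ge0$ be locally Lipschitz and satisfy \eqref{almost}. Assume that
\[0\in\partial\{w>0\},\qquad\|\nabla w\|_{L^\infty(B_1)}=1,\qquad|\nabla w|\le C_1\br{x}^\beta.\]
Then there is $e$ such that $\|\nabla w-V_e(x\cdot e)e\|_*\le\eps$ and
\[w>0\ \text{ on }B_{1/\eps}\cap\{x\cdot e\ge\eps\},\qquad w=0\ \text{ on }B_{1/\eps}\cap\{x\cdot e\le-\eps\}.\]
\end{prop}

\begin{proof}
Let $A_k,w_k$ satisfy the assumptions with $\eta_k\to0$. It suffices to show that the conclusion holds for some $k$. Along a subsequence, $A_k\to A$ and $w_k\to w$ locally uniformly. By \eqref{subgrad}, $\sup_{B_2}w\ge1$. So Proposition~\ref{classif} applies, and $\nabla w=aV_e(x\cdot e-s_0)e$. Since $w\in C^1$, inequality \eqref{subgrad} for all $h$ of a fixed small length shows that $\nabla w_k\to\nabla w$ in $L^\infty_{\rm loc}$. As $\beta<\sigma$, we get $\|\nabla w_k-\nabla w\|_*\to0$.

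Fix $R\ge1$ and let $H:=B_R\cap\{h\cdot e>1/R\}$. For $h\in H$ we have $\Delta_hw\ge0$ on $\R^d$ and $\Delta_hw\ge a/R$ on $\{x\cdot e\ge s_0+1\}$. Also $\|\Delta_hw_k-\Delta_hw\|_*\to0$ uniformly in $h\in H$. For large $k$, Lemma~\ref{positivity}(i) with $G=B_{2R}\cap\{w_k>0\}$ therefore gives $\Delta_hw_k\ge0$ on $B_R$ for all $h\in H$. By \eqref{cone}, $w_k>0$ on $H$ and $w_k=0$ on $-H$.

As $R$ is arbitrary, it follows that $A\Delta_{te}w\le0$ in $\{x\cdot e>0\}$. By Lemma~\ref{minimum}(iii), $\Delta_{te}w>0$ there for all $t>0$, so $s_0=0$. The normalization gives $a=1$. Since the profiles converge, the conclusion holds for large $k$.
\end{proof}

From now on $A\in\LL$ is the fixed operator of Theorem~\ref{main-1}, and constants may depend on it. The next lemma converts a local solution into a global one.

\begin{lem}\label{reduction}
Let $f,g,\varphi$ be as in Theorem~\ref{main-1}, with $B_\delta\subseteq U$, and assume that the sum of norms in \eqref{main-est} is at most $1$. There are a constant $C_0=C_0(\delta)$, a compactly supported Lipschitz function $w\ge0$ with $w=f-\varphi$ on $B_{\delta/4}$, and a function $\phi\in C_b^{1+\beta}(\R^d)$ with the following properties. The function $w$ satisfies \eqref{almost} with $\eta=C_0$, and $u:=w+\phi$ satisfies
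\begin{equation}\label{u-eq}
Au=u\ \text{ in }\Omega:=\{w>0\},\qquad\|\nabla w\|_\infty+\|\nabla u\|_\infty+[\nabla\phi]_{\beta,\R^d}\le C_0.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{basic}(v), $w^0:=f-\varphi$ solves \eqref{obstacle} in $B_\delta$ with obstacle $0$ and right-hand side $g^0:=g-A\varphi\in C_b^\kappa(B_\delta)$. The negative part of $w^0$ vanishes on $B_\delta$, so Lemma~\ref{minimum}(iv) shows that $|Aw^0|\le C$ in $B_{7\delta/8}$. By Lemma~\ref{interior}, $w^0$ is bounded in $C_b^\theta(B_{3\delta/4})$ for $\theta:=\max\{\sigma,\kappa\}$.

Take non-negative $\chi_1\in C_c^\infty(B_{3\delta/4})$ and $\chi\in C_c^\infty(B_{3\delta/8})$ which equal $1$ on $B_{\delta/2}$ and $B_{\delta/4}$, respectively. Then $w^1:=\chi_1w^0\in C_b^\theta(\R^d)$ solves the obstacle problem in $B_{3\delta/8}$ with right-hand side
\[g^1:=g^0-\int_{|y|\ge\delta/8}\big((1-\chi_1)w^0\big)(\cdot+y)\,\nu(dy)\in C_b^\kappa(B_{3\delta/8}).\]
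Let $w:=\chi w^1$ and $\Gamma:=\int\Delta_yw^1\,\Delta_y\chi\,\nu(dy)$. The integrand has $C_b^\kappa$-norm at most $C\min\{1,|y|\}^{1+\theta-\kappa}$, and $1+\theta-\kappa=\alpha+\theta-\beta>\alpha$. So $\Gamma\in C_b^\kappa(\R^d)$. The product rule $Aw=\chi Aw^1+w^1A\chi+\Gamma$ holds for mollifications of $w^1$, and hence for $w^1$. With $g^2:=\chi g^1+w^1A\chi+\Gamma$ we obtain
\[Aw\le g^2\ \text{ in }\R^d,\qquad Aw=g^2\ \text{ in }\Omega,\qquad\|g^2\|_{C_b^\kappa(\R^d)}\le C.\]
This gives the second inequality in \eqref{almost}.

Set $\phi:=\int_0^\infty e^{-t}P_t(g^2-w)\,dt$. By Lemma~\ref{basic}(v), $\|\phi\|_{C_b^{1+\beta}}\le C$. We have $u-Au=g^2-Aw$, so $Au\le u$ in $\R^d$ with equality in $\Omega$. Consequently, both functions
\[z=\Delta_hu\qquad\text{and}\qquad z=(1-t)u(\cdot-th)+tu(\cdot+(1-t)h)-u\]
satisfy $Az\le z$ in $\Omega$. Since $u\ge\phi$ with equality on $\Omega^c$, they are bounded below on $\Omega^c$ by $-C|h|$ and $-Ct|h|^{1+\beta}$, respectively. By Lemma~\ref{minimum}(ii) these bounds hold on $\R^d$. Subtracting $\phi$ gives the remaining claims.
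\end{proof}

We now iterate Proposition~\ref{flat} over all small scales.

\begin{prop}\label{iteration}
The function $w$ from Lemma~\ref{reduction} belongs to $C^1(\R^d)$. There are constants $M$ and $C$, which depend on $w$ only through $C_0$, with the following property. Let $0\in\partial\Omega$ and $N(r):=\|\nabla w\|_{L^\infty(B_r)}$. Then either $N(r)\le Mr^\beta$ for all $r>0$, or
\[r_0:=\sup\{r;\,N(r)>Mr^\beta\}\in(0,1]\]
and there are $a>0$ and a unit vector $n$ such that
\begin{enumerate}
\item $C^{-1}r_0^\beta\,V_n(r)/V_n(r_0)\le N(r)\le Cr_0^\beta\,V_n(r)/V_n(r_0)$ for $r\le r_0$;
\item for $r\le r_0$ and $x\in B_r$, we have $w(x)>0$ if $x\cdot n>Cr^{1+\beta}/N(r)$, and $w(x)=0$ if $x\cdot n<-Cr^{1+\beta}/N(r)$;
\item $\nabla w(x)=aV_n(x\cdot n)\,n+o(V_n(|x|))$ as $x\to0$.
\end{enumerate}
The same holds, after a translation, at every point of $\partial\Omega$.
\end{prop}

\begin{proof}
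We first choose the constants. Fix $\beta'\in(\gamma,\beta)$. By \eqref{def-gamma} and Lemma~\ref{profile} there is $C_1\ge4$ such that every profile $V$ of $A^{(r)}$, $r\le1$, satisfies
\begin{equation}\label{V-scal}
V(s')\le\tfrac14C_1(s'/s)^\gamma V(s)\quad\text{for }0<s\le s'\le1,\qquad\|V(x\cdot e)\|_*\le C_1.
\end{equation}
Choose $\rho\in(0,1)$ so small that, for all these profiles,
\[2\rho^{\beta'}\le V(\rho)\le\tfrac14,\qquad3C_1\rho^\sigma\le\rho^\beta,\qquad\rho^{\beta-\beta'}\le\tfrac12.\]
Let $\delta_0$ be the constant which Lemma~\ref{approx} gives for the error $\rho^\sigma$. Let $\eps\le\min\{\delta_0^2,\rho^\sigma\}$; it will be decreased finitely many times in Steps 2 and 3, where the constants $C$ do not depend on $\eps$. Take $\eta\le\eps^2$ from Proposition~\ref{flat}, and set $M:=C_0/\eta$.

Assume that the first alternative fails. As $N\le C_0\le M$, we have $r_0\le1$. Since $N$ is monotone, $N(r_0)=Mr_0^\beta$. Set
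\[r_k:=\rho^kr_0,\qquad N_k:=N(r_k),\qquad w_k:=\frac{w(r_k\,\cdot)}{r_kN_k},\qquad\eta_k:=\frac{C_0r_k^\beta}{N_k},\]
and $\Omega_k:=\{w_k>0\}$, $A_k:=A^{(r_k)}$. As $\kappa+\alpha=1+\beta$, the pair $A_k,w_k$ satisfies \eqref{almost} with $\eta_k$. We use repeatedly that $\nabla w_{k+1}=(N_k/N_{k+1})\nabla w_k(\rho\,\cdot)$, and that
\begin{equation}\label{rescale}
\|z\|_*\le L\ \text{ and }\ |z|\le L\rho^\sigma\text{ on }B_1\quad\Longrightarrow\quad\|z(\rho\,\cdot)\|_*\le L\rho^\sigma.
\end{equation}

\textbf{Step 1: Proposition~\ref{flat} applies to each $w_k$, and}
\begin{equation}\label{ratio}
\rho^{\beta'}\le N_{k+1}/N_k\le\tfrac12.
\end{equation}
We show by induction that $\eta_k\le\eta$ and $|\nabla w_k|\le C_1\br{x}^\beta$. For $k=0$ this follows from the definition of $r_0$. If it holds for $k$, Proposition~\ref{flat} provides a direction $e_k$. Denote by $V^k$ the profile of $A_k$ in that direction. Since $\eps\le V^k(\rho)/2$,
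\[\tfrac12V^k(s)\le N(sr_k)/N_k\le2V^k(s),\qquad s\in[\rho,1].\]
This gives \eqref{ratio}, and hence $\eta_{k+1}\le\eta_k/2$. It also gives $N(sr_k)\le C_1(s/\rho)^\beta N_{k+1}$ for $s\in[\rho,1]$, by \eqref{V-scal}. For $s\ge1$ the same bound follows from \eqref{ratio} and the induction hypothesis. The induction is complete.

In both alternatives $N(r)\to0$ as $r\to0$, and this holds at every point of $\partial\Omega$. In $\Omega$ we have $A\nabla u=\nabla u$, so $\nabla u$ is continuous there by Lemma~\ref{interior}. Hence $w\in C^1(\R^d)$ and $\nabla w=0$ on $\Omega^c$. By \eqref{u-eq}, the continuous field $Z_k:=(\nabla u(r_k\,\cdot)-\nabla u(0))/N_k$ satisfies
\begin{equation}\label{Zk}
|Z_k-\nabla w_k|\le\eta_k|x|^\beta\ \text{ on }\R^d,\qquad|A_kZ_k|\le\eta_k\ \text{ in }\Omega_k.
\end{equation}

\textbf{Step 2: The normal.} Set $D_k:=\eps\eta_k/\eta_0$. Then $\eta_k\le\eps D_k$ and $\rho^\beta D_k\le D_{k+1}\le D_k/2$. We claim that there is a unit vector $n$ such that
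\begin{equation}\label{normal}
\|\nabla w_k-(\partial_nw_k)n\|_*\le CD_k,\qquad|e_k-n|\le C\eps\qquad\text{for all }k.
\end{equation}
Suppose that $|h|\le2$ and $\|h\cdot\nabla w_k\|_*\le D_k$. By \eqref{Zk} and Step 1, Lemma~\ref{approx} applies to $z:=h\cdot Z_k/(2D_k)$ with $G=\Omega_k\cap B_{1/\delta_0}$. So $|z-\lambda V^k(x\cdot e_k)|\le\rho^\sigma$ on $B_1$ for some $|\lambda|\le1$. Let $h':=h-2\lambda D_ke_k$. Since $|e_k\cdot\nabla w_k-V^k(x\cdot e_k)|\le\eps$ on $B_1$, we have
\[|h'\cdot\nabla w_k|\le(2\rho^\sigma+4\eps)D_k\le6\rho^\sigma D_k\ \text{ on }B_1,\qquad\|h'\cdot\nabla w_k\|_*\le3C_1D_k.\]
By \eqref{rescale},
\[\|h'\cdot\nabla w_{k+1}\|_*\le\frac{N_k}{N_{k+1}}\,3C_1\rho^\sigma D_k\le\frac{N_k}{N_{k+1}}\,\rho^\beta D_k=D_{k+1}.\]

We can start this procedure at $k=0$ with any unit vector $h_0\perp e_0$. We obtain vectors $h_k\to h_\infty$ with $|h_\infty-h_k|\le4D_k$, and so $\|h_\infty\cdot\nabla w_k\|_*\le CD_k$. Do this for an orthonormal basis of $e_0^\perp$. The $d-1$ limits are within $4\eps$ of that basis. A unit vector $n$ orthogonal to them therefore satisfies the first bound in \eqref{normal}.

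Since $|\nabla w_k(e_k)-e_k|\le\eps$, each $e_k$ is within $C\eps$ of $n$ or of $-n$. Moreover,
\[e_k\cdot e_{k+1}\ge e_k\cdot\nabla w_{k+1}(e_{k+1})-\eps=\frac{N_k}{N_{k+1}}\,e_k\cdot\nabla w_k(\rho e_{k+1})-\eps\ge-C\eps.\]
So the sign does not depend on $k$, and \eqref{normal} holds for $n$ or for $-n$.

\textbf{Step 3: Proof of (ii).} Let $C_2\ge1$, and let $h\in B_1$ satisfy $h\cdot n>C_2D_k$. Set $z:=\Delta_hw_k/(h\cdot n)$. By \eqref{normal} and Step 1,
\[\Big\|z-\int_0^1V^k((x+th)\cdot e_k)\,dt\Big\|_*\le\eps':=C(\eps+1/C_2).\]
Hence $z\ge-\eps'\br{x}^\sigma$. If $\eps'$ is small, then also $z\ge\frac12$ on $x+S(e_k,4)$ for all $x\in B_2$. Furthermore, $A_kz\le\eta_k/D_k\le\eps'$ in $\Omega_k$ and $z\ge0$ on $\Omega_k^c$. We fix $C_2$ so large and $\eps$ so small that Lemma~\ref{positivity}(i) applies. Then $z\ge0$ on $B_1$, and \eqref{cone} gives
\begin{equation}\label{strip}
w_k>0\ \text{ on }B_1\cap\{x\cdot n>C_2D_k\},\qquad w_k=0\ \text{ on }B_1\cap\{x\cdot n<-C_2D_k\}.
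\end{equation}
Now $\eps$ and $M$ are fixed, and $D_k$ is a constant multiple of $r_k^\beta/N_k$. So \eqref{strip} proves (ii).

\textbf{Step 4: Proof of (i) and (iii).} Let $W_k(x):=V_n(r_k\,x\cdot n)/V_n(r_k)$, which is the profile of $A_k$ in direction $n$. Set
\[y_k:=\min_{a\in\R}\|\partial_nw_k-aW_k\|_*\le C_1,\]
and let $a_k$ be a minimizer; then $|a_k|\le2C_1$. We use \eqref{strip} at the index $k-j$, where $j$ is fixed with $\rho^{-j}\ge2/\delta_0$. This shows that, for $k$ larger than a constant,
\[B_{2/\delta_0}\cap\{x\cdot n>C_3D_k\}\subseteq B_{2/\delta_0}\cap\Omega_k\subseteq\{x\cdot n>-C_3D_k\},\qquad C_3D_k\le\delta_0.\]
By \eqref{Zk} and Lemma~\ref{positivity}(ii), both $|n\cdot Z_k|$ and $W_k$ are at most $CD_k^{\gamma_0}$ on $B_{1/\delta_0}\cap\{x\cdot n\le C_3D_k\}$. Put $E_k:=y_k+C_4D_k^{\gamma_0}$ with a large constant $C_4$. Then $\eta_k\le\rho^\sigma E_k$, and Lemma~\ref{approx} applies to $(n\cdot Z_k-a_kW_k)/E_k$ with $G=B_{1/\delta_0}\cap\{x\cdot n>C_3D_k\}$. So there is $a'$ with $|a'-a_k|\le E_k$ and
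\[|\partial_nw_k-a'W_k|\le2\rho^\sigma E_k\ \text{ on }B_1,\qquad\|\partial_nw_k-a'W_k\|_*\le2C_1E_k.\]
By \eqref{rescale} and \eqref{ratio},
\[y_{k+1}\le\rho^{\beta-\beta'}E_k\le\tfrac12y_k+C2^{-\gamma_0k},\]
and therefore $y_k\le C2^{-\gamma_0k}$ for all $k$. Together with \eqref{normal}, this gives $\|\nabla w_k-a_kW_kn\|_*\le C2^{-\gamma_0k}$. Taking suprema over $B_1$, we find $|a_k|=1+O(2^{-\gamma_0k})$. Since $\partial_nw_k(e_k)\ge\frac12$, we have $a_k>0$ for $k$ larger than a constant. Hence
\begin{equation}\label{conv}
\|\nabla w_k-W_kn\|_*\le C2^{-\gamma_0k}.
\end{equation}
Taking suprema over $B_\rho$, we get $N_{k+1}/N_k=V_n(r_{k+1})/V_n(r_k)+O(2^{-\gamma_0k})$. Both ratios lie in $[\rho^{\beta'},1]$, so the increments of $\log(N_k/V_n(r_k))$ are $O(2^{-\gamma_0k})$. Thus $N_k/V_n(r_k)$ stays comparable to $Mr_0^\beta/V_n(r_0)$ and converges to some $a>0$. This proves (i), and (iii) follows from \eqref{conv}.
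\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-1}]
Set $\omega(r):=1$ for $r>1$. By \eqref{def-gamma}, $\omega(R)\le C(R/r)^\beta\omega(r)$ for $r\le R$, and $r^\beta\le Cv_e(r)\le C\omega(r)$ for $r\le1$. After translating and normalizing, it is enough to prove $|\nabla w(x)-\nabla w(y)|\le C\omega(|x-y|)$ for the function $w$ from Lemma~\ref{reduction}.

At every point of $\partial\Omega$ we have $N(r)\le C\omega(r)$ for all $r>0$. This is clear if $r\ge1$ or $N(r)\le Mr^\beta$. Otherwise $r\le r_0$, and it follows from Proposition~\ref{iteration}(i) because $r_0^\beta\le CV_n(r_0)$.

Since $\nabla w=0$ on $\Omega^c$, we may assume $x\in\Omega$. Let $s:=\min\{1,d(x,\partial\Omega)\}$. If $|x-y|\ge s/2$, then $|\nabla w(x)|+|\nabla w(y)|\le C\omega(|x-y|)$. If $|x-y|<s/2$, consider $z:=\nabla u-\nabla\phi(x)$. It satisfies $|z|\le C\omega(s)\br{(\cdot-x)/s}^\beta$ on $\R^d$ and $|Az|\le C$ in $B(x,s)$. By Lemma~\ref{interior},
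\[|z(x)-z(y)|\le C(\omega(s)+s^\alpha)(|x-y|/s)^\beta\le C\omega(|x-y|).\]
As $\nabla\phi$ is $\beta$-H\"older continuous, this proves \eqref{main-est}.

For the optimality, fix $e$ and let $f(x):=\chi(x)\int_0^{x\cdot e}V_e(s)\,ds$, where $\chi\in C_c^\infty(B_3)$ equals $1$ on $B_2$. By Lemma~\ref{minimum}(iv), $\mu:=A(V_e(x\cdot e))$ is a non-negative measure, and it is supported in $\{x\cdot e\le0\}$. Since $\nabla f-V_e(x\cdot e)e$ vanishes on $B_2$, we have $|\nabla Af-\mu e|\le C$ in $B_1$. So $g:=Af$ is Lipschitz on $B_1\cap\{x\cdot e>0\}$. It is bounded there as well, as one sees by testing against a bump function. For $x\cdot e\le0$ put $g(x):=g(x-(x\cdot e)e)+C|x\cdot e|$. As $\partial_eAf\ge-C$, we get $Af\le g$ in $B_1$. Thus $f$ solves \eqref{obstacle} in $B_1$ with $\varphi=0$, and the norms in \eqref{main-est} are bounded uniformly in $e$. Finally, $|\nabla f(re)-\nabla f(0)|=V_e(r)\ge cv_e(r)$.
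\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-2}]
The two cases exclude each other because $v_n(r)\ge cr^\gamma$. Let $x_0=0$ and take $w$ from Lemma~\ref{reduction}. If $0$ is not degenerate, then the second alternative of Proposition~\ref{iteration} holds. Integrating (iii) gives $w(rn)\asymp rv_n(r)$.

By (i) we can fix $s>0$ with $N(s)>M(2s)^\beta$. Then the second alternative holds at each $x\in\partial\Omega\cap B_s$, with $r_0(x)\ge2s$ and a vector $n(x)$. By (i) and (ii), there is a constant $C$ such that for all these $x$, all $r\le2s$ and $y\in B(x,r)$,
\[w(y)>0\ \text{ if }(y-x)\cdot n(x)>Cr^{1+\beta-\gamma},\qquad w(y)=0\ \text{ if }(y-x)\cdot n(x)<-Cr^{1+\beta-\gamma}.\]
Let $x,x'\in\partial\Omega$ be close to $0$, and use this at both points with $r=4|x-x'|$. We obtain
\[|(x'-x)\cdot n(x)|\le C|x-x'|^{1+\beta-\gamma},\qquad|n(x)-n(x')|\le C|x-x'|^{\beta-\gamma}.\]
Hence, in a small cylinder around $0$, each line parallel to $n(0)$ meets $\partial\Omega$ exactly once, and $\Omega$ lies above this point. The two inequalities show that the resulting graph is of class $C^{1+\beta-\gamma}$, with normal $n(x)$.
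\end{proof}

For the rest of the paper, $A$ is again an operator satisfying (H1), (H2), and $\tilde A\in\LL$ is its modification. For bounded $z$, Lemma~\ref{minimum} holds for $A$ with the same proof. We need the following lemma of Hopf type.

\begin{lem}\label{hopf}
Let $\beta'>\gamma$ and $q\ge0$. Let $B$ be a ball with $0\in\partial B$ and inner normal $n$ at $0$. There are a compact set $F\subseteq B$, a sequence $s_k\downarrow0$ and $c>0$ such that
\[z(s_kn)\ge c\,s_k^{\beta'}\min_Fz\]
for all $k$ and all non-negative $z\in C_b(\R^d)$ with $Az\le qz$ in $B$.
\end{lem}

\begin{proof}
We may assume that $B\subseteq B_{1/4}$. Multiply $z$ by a cut-off function $0\le\chi\le1$ which equals $1$ on $B_{1/4}$ and vanishes outside $B_{1/2}$. This does not increase $Az$ in $B$. Afterwards $(\tilde A-A)z$ is a constant multiple of $z$ in $B$. So, enlarging $q$, we may assume that $A=\tilde A$.

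Let $F_r:=\{x;\,x\cdot n\ge r,\ |x|\le(3K+2)r\}$ and $m(r):=\min_{F_r}z$. For small $r$ we have $F_r\subseteq B$. Let $0<\rho<1/(3K+2)$, and let $r$ be so small that $qr^\alpha\le1$ and $B_{2r}\cap\{x\cdot n>\rho r/2\}\subseteq B$. Denote by $V$ the profile of $A^{(r)}$ in direction $n$. If $m(r)>0$, set
\[Z:=z(r\,\cdot)/m(r)-c_0V(x\cdot n-\rho/2),\qquad G:=B_2\cap\{Z<0\}.\]
Then $A^{(r)}Z\le c_0V(2)\le2c_0$ in $G$, and $Z\ge-Cc_0\br{x}^\sigma$. If $c_0$ is small, then $Z\ge\frac12$ on $F_1$, and $F_1$ contains $x+S(n,3)$ for all $x\in B_2$. Lemma~\ref{positivity}(i) gives $Z\ge0$ on $B_1$, for a constant $c_0$ which does not depend on $\rho$. Hence
\[m(\rho r)\ge c_0V(\rho/2)\,m(r)\ge c\rho^\gamma m(r)\ge\rho^{\beta'}m(r)\]
if $\rho$ is fixed small enough. The claim follows with $F:=F_r$ and $s_k:=\rho^kr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-3}]
Theorem~\ref{main-2} applies to each $f_\lambda$. Write $w_\lambda:=f_\lambda-\varphi+\lambda$ and $\Omega_\lambda:=\{w_\lambda>0\}$.

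\textbf{Step 1: The Gittins index.} Let $H:=\varphi-q^{-1}A\varphi\in C_b^2(\R^d)$. For stopping times $\tau$ with $m_\tau:=\E\int_0^\tau qe^{-qt}\,dt>0$, set
\[H_\tau(x):=\frac1{m_\tau}\,\E\int_0^\tau qe^{-qt}H(x+X_t)\,dt,\qquad I(x):=\inf_\tau H_\tau(x).\]
Each $H_\tau$ is an average of translates of $H$. So $|\nabla H_\tau|+|\nabla^2H_\tau|\le L$ for a constant $L$, and $I$ is Lipschitz. By Dynkin's formula,
\begin{equation}\label{gittins}
w_\lambda(x)=\sup_\tau m_\tau\big(\lambda-H_\tau(x)\big)^+.
\end{equation}
Thus $\Omega_\lambda=\{I<\lambda\}$ and $\partial\Omega_\lambda\subseteq\{I=\lambda\}$. By the coarea formula, this set has locally finite $\HH^{d-1}$-measure for almost every $\lambda$.

\textbf{Step 2: Every degenerate point of $\partial\Omega_\lambda$ lies in the closed set}
\[\mathcal Z:=\{x;\,I(y)\le I(x)+L|y-x|^2\text{ for all }y\in\R^d\}.\]
Let $0\in\partial\Omega_\lambda$. Let $\mathcal P$ be the set of all limits of sequences $\nabla H_{\tau_j}(0)$ for which $H_{\tau_j}(0)\to\lambda$. It is compact and non-empty, and
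\begin{equation}\label{supergrad}
I(y)\le\lambda+p\cdot y+L|y|^2,\qquad y\in\R^d,
\end{equation}
for all $p\in\mathcal P$, and hence for all $p$ in the convex hull of $\mathcal P$. If this hull contains $0$, then $0\in\mathcal Z$. Otherwise there is $h\in\R^d$ with $p\cdot h\le-2$ for all $p\in\mathcal P$. We show that in this case $0$ is not degenerate.

By \eqref{supergrad}, $\Omega_\lambda$ contains a ball $B$ with $0\in\partial B$. Fix $\beta'\in(\gamma,\beta)$ and take $n,F,s_k$ from Lemma~\ref{hopf}. For $s>0$, the function $z_s:=(w_{\lambda+s}-w_\lambda)/s$ is non-negative and satisfies $Az_s\le qz_s-q$ in $B$. Let $\zeta\in C_c^\infty(B)$ equal $1$ on $F$. Lemma~\ref{minimum}(ii), applied to $z_s-c\zeta$, gives $z_s\ge c$ on $F$ with $c>0$ independent of $s$. Hence, by Lemma~\ref{hopf},
\begin{equation}\label{lower}
w_{\lambda+s}(s_kn)\ge s\,z_s(s_kn)\ge c\,s\,s_k^{\beta'},\qquad s>0.
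\end{equation}

By the definition of $\mathcal P$ and the uniform bounds on $H_\tau$, there is $\varrho>0$ with the following property: if $|x|\le\varrho$ and $H_\tau(x)<\lambda+\varrho$, then $h\cdot\nabla H_\tau\le-1$ on the segment from $x$ to $x+\varrho h$. So for $|x|\le\varrho$ and $0<s\le\varrho$ we have
\[\lambda-H_\tau(x+sh)\ge\lambda+s-H_\tau(x)\]
whenever the right-hand side is positive. By \eqref{gittins}, $w_\lambda(x+sh)\ge w_{\lambda+s}(x)$. With $s=s_k$ and $x=s_kn$, inequality \eqref{lower} gives $w_\lambda(s_k(n+h))\ge cs_k^{1+\beta'}$ for large $k$. As $\beta'<\beta$, the point $0$ is not degenerate.

\textbf{Conclusion of the proof:} For $x,y\in\mathcal Z$ we have $|I(x)-I(y)|\le L|x-y|^2$. If $d=1$, it follows that $I(\mathcal Z)$ is a null set, and we are done.

Let $d\ge2$. Suppose that $E\subseteq\mathcal Z$ is a bounded Borel set with $|I(x)-I(y)|\le\ell|x-y|^2$ for all $x,y\in E$ whose distance is below some threshold. Cover $E$ by small cubes $Q_i$. The set $I(E\cap Q_i)$ lies in an interval of length $\ell(\diam Q_i)^2$. Optimizing over the cover, we obtain for the upper integral of the Hausdorff content
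\begin{equation}\label{sard}
\int^*\HH_\infty^{d-2}(E\cap\{I=\lambda\})\,d\lambda\le C\ell\,|E|.
\end{equation}
The points of $\mathcal Z\cap B_R$ which are not density points of $\mathcal Z$ form a null set. By \eqref{sard} with $\ell=L$, they contribute nothing.

Now let $x\in\mathcal Z$ be a density point and $m\in\mathbb N$. Every $y\in\mathcal Z$ close enough to $x$ can be joined to $x$ by a chain in $\mathcal Z$ with $m$ steps of length at most $3|x-y|/m$. Hence $|I(x)-I(y)|\le9L|x-y|^2/m$. So the density points in $\mathcal Z\cap B_R$ form a countable disjoint union of sets $E$ as above, with $\ell=9L/m$. We sum \eqref{sard} over these sets and let $m\to\infty$. This shows that $\HH^{d-2}(\mathcal Z\cap\{I=\lambda\})=0$ for almost every $\lambda$. For $d=2$ this means that the set is empty.
\end{proof}

\section{Examples}\label{sec-ex}

We compute the modulus $\omega$ for two families of processes, and then discuss a stopping problem without degenerate points. Both computations use the inversion formula
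\begin{equation}\label{inversion}
\PP(e\cdot X_t<0)=\frac12-\frac1\pi\int_0^\infty\im\exp(-t\psi(se))\,\frac{ds}{s}.
\end{equation}

\begin{cor}\label{ex-sym}
Assume \textup{(H1), (H2)}, and let $|\im\psi(\xi)|\le C(1+|\xi|^{\alpha'})$ for some $\alpha'\in(0,\alpha)$. Then $v_e(r)\asymp r^{\alpha/2}$ uniformly in $e$, and we can take $\gamma=\alpha/2$. The solutions in Theorem~\ref{main-1} belong to $C_b^{1+\alpha/2}(U_\delta)$, and the free boundary is of class $C^{\kappa+\alpha/2}$ near regular points.
\end{cor}

\begin{proof}
The exponent of $\tilde A$ satisfies $|\im\tilde\psi(\xi)|\le C|\xi|^{\alpha'}$ and $\re\tilde\psi(\xi)\ge c|\xi|^\alpha$ for all $\xi$. By \eqref{inversion}, $\PP(e\cdot X_t<0)=\frac12+O(t^{1-\alpha'/\alpha})$ for $t\le1$.
\end{proof}

By Remark~\ref{rem-H}, the corollary covers
\begin{itemize}
\item all symmetric processes with $\psi(\xi)\asymp|\xi|^\alpha$ at infinity, including all non-degenerate symmetric stable processes and processes with a purely atomic L\'evy measure;
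\item the same processes with an arbitrary drift, if $\alpha>1$.
\end{itemize}
It also covers vectors of independent CGMY processes with a common index $\alpha\in(1,2)$.

\begin{cor}
Let $(X_t)_{t\ge0}$ be strictly $\alpha$-stable, and assume that its spectral measure charges every open hemisphere. Set
\[\gamma(e):=\frac\alpha2+\frac1\pi\arg\psi(e).\]
Then Theorems~\ref{main-1}--\ref{main-3} hold with $v_e(r)=r^{\gamma(e)}$ and $\gamma=\max_e\gamma(e)$. The optimal regularity of solutions is $C^{1+\min_e\gamma(e)}$.
\end{cor}

\begin{proof}
Condition (H1) follows from the homogeneity of $\psi$. If $\mu$ is the spectral measure, then $\nu(\{y\cdot e\ge r\})=\alpha^{-1}r^{-\alpha}\int(\theta\cdot e)_+^\alpha\,\mu(d\theta)$. The integral is positive and continuous in $e$, which gives (H2). By \eqref{inversion}, $\PP(e\cdot X_t<0)=\gamma(e)/\alpha$.
\end{proof}

For $A=-(-\Delta)^{1/2}+b\cdot\nabla$ this gives $\gamma(e)=\frac12-\frac1\pi\arctan(b\cdot e)$, the exponent found in \cite{FR18}.

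In the last example the reward has a kink, so the local form of Theorems~\ref{main-1} and \ref{main-2} is needed.

\begin{exa}[Perpetual American basket put]
Assume (H1), (H2), and let $q>0$ be such that $\E e^{X_1^i}\le e^q$ for $i=1,\dots,d$. Set
\[\ell(x):=1-\sum_{i=1}^de^{x_i},\qquad f(x):=\sup_\tau\E e^{-q\tau}\ell^+(x+X_\tau).\]
Then every boundary point of the exercise region $\Sigma:=\{f=\ell^+\}$ is regular. In particular, $\partial\Sigma$ is a hypersurface of class $C^{1+\beta-\gamma}$ for every $\beta\in(\gamma,\min\{1,\alpha\})$.
\end{exa}

\begin{proof}
The reward $\ell^+$ is bounded and Lipschitz. By Lemma~\ref{minimum}(iii), $f>0$, so $\Sigma=\{f\le\ell\}\subseteq\{\ell>0\}$. Hence the obstacle is smooth near $\Sigma$, and Theorems~\ref{main-1} and \ref{main-2} apply locally. Together with Lemma~\ref{interior} for $\tilde A$, they show that $f\in C^1_b(\R^d)$.

In the variables $e^{x_1},\dots,e^{x_d}$, the function $f$ is convex and $\ell$ is affine, so $\Sigma$ is convex in these variables. Therefore each $x_0\in\partial\Sigma$ lies on the boundary of a ball $B\subseteq\Sigma^c$.

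Let $w:=f-\ell$. Since $e^{-qt+X_t^i}$ is a supermartingale, optional stopping gives $\partial_if\ge-e^{x_i}$. Thus $\partial_iw=\partial_if+e^{x_i}\ge0$, and $A\partial_iw\le q\,\partial_iw$ in $B$. This inequality is preserved if we multiply $\partial_iw$ by a cut-off function which equals $1$ near $\bar B$. As $w(x_0)=0$ and $w>0$ in $B$, some $\partial_iw$ does not vanish identically in $B$. By Lemma~\ref{minimum}(iii) it is positive in $B$. Lemma~\ref{hopf} with $\beta'\in(\gamma,\beta)$ now shows that $x_0$ is not degenerate.
\end{proof}

\appendix
\section{}

It remains to prove the two lemmas from Section~\ref{sec-def}.

\begin{proof}[Proof of Lemma~\ref{basic}]
(i) We use the standard bound $|b|+\int\min\{1,|y|^2\}\,\nu(dy)\le C\sup_{|\xi|\le1}|\psi(\xi)|$. It gives the first claim, and the second one for $r=1$. The third claim for $r=1$ follows from Dynkin's formula for a bump function. The general case follows by scaling.

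(ii) For large $K$ we have $\nu(S(e,r))\ge\Lambda^{-1}r^{-\alpha}-C(Kr)^{-\alpha}\ge cr^{-\alpha}$. If $e=\xi/|\xi|$ and $r=1/(K|\xi|)$, then $1-\cos(y\cdot\xi)\ge c$ on $S(e,r)$.

(iii) By scaling, let $t=1$. Write $X_1=Y+Y'$, where $Y'$ is the sum of the jumps of size at least $1$. The exponent $\psi_0$ of $Y$ is smooth, its derivatives have uniform polynomial bounds, and $\re\psi_0\ge c|\xi|^\alpha-C$. So the density of $Y$ is bounded in the Schwartz space, uniformly in $A$. By (i), $\PP(|Y'|\ge r)\le Cr^{-\alpha}$. The claim follows by convolving the two laws.

(iv) By (i), the laws of $X_1$ are tight. Along a weakly convergent subsequence, the exponents converge locally uniformly to an exponent $\psi$, and $\int\zeta\,d\nu_k\to\int\zeta\,d\nu$ for all $\zeta\in C_b(\R^d)$ which vanish near $0$; see \cite[Sections 7 and 8]{Sa}. The sets $\{y\cdot e\ge r\}$ are closed, so the limit is in $\LL$. For $\zeta\in C_c^\infty(\R^d)$, Fourier inversion shows that $A_k^*\zeta\to A^*\zeta$ uniformly. By (i), $\int_{|x|>R}|A_k^*\zeta|\br{x}^\sigma\,dx\le CR^{\sigma-\alpha}$ for large $R$. This gives the second claim.

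(v) Let $\varphi=\sum_{j\ge0}\varphi_j$ be the Littlewood--Paley decomposition of $\varphi\in C_b^{\kappa+\alpha}$. By (i) and scaling, $\|A\varphi_j\|_\infty+2^{-j}\|\nabla A\varphi_j\|_\infty\le C2^{-j\kappa}\|\varphi\|_{C_b^{\kappa+\alpha}}$, which proves the first claim. If $g\in C_b^\kappa$, we split $g$ into its mollification at scale $t^{1/\alpha}$ and a remainder. Then (iii) gives $\|\nabla^jP_tg\|_\infty\le Ct^{(\kappa-j)/\alpha}\|g\|_{C_b^\kappa}$ for $j=1,2$. To bound $\int_0^\infty e^{-t}|\nabla P_tg(x)-\nabla P_tg(y)|\,dt$, use $j=1$ for $t\le|x-y|^\alpha$ and $j=2$ otherwise.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{profile}]
Let $Y_t:=e\cdot X_t$. By Lemma~\ref{basic}, $Y_t$ has a density bounded by $Ct^{-1/\alpha}$, and $\E\min\{1,|Y_t|\}\le\E|Y_t|^{\alpha/2}\le Ct^{1/2}$. Moreover,
\begin{equation}\label{sign}
c\le\PP(Y_t<0)\le1-c,\qquad t>0.
\end{equation}
To see this, let $t=1$ by scaling. For a large constant $R$, the part of $X_1$ without the jumps of size at least $1$ lies in $B_R$ with probability at least $\frac12$. Independently, with probability at least $c$ there is exactly one such jump $y$, and $y\cdot e\le-R$. The same argument applies to $-e$.

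By \eqref{sign} and Rogozin's criteria \cite[Section VI.3]{Be}, $0$ is regular for both half-lines and $Y$ oscillates. Consider the ladder height process of $-Y$. It is a subordinator without killing. Let $\Phi$ be its Laplace exponent, $\mathsf d$ its drift, $\bar\Pi$ the tail of its L\'evy measure and $V$ its renewal function, extended by $0$ to $(-\infty,0]$. The function $V$ is non-decreasing and subadditive on $[0,\infty)$. We set $V_e:=V/V(1)$ and use four classical facts.
\begin{enumerate}[label=(\alph*)]
\item $V(r)\asymp1/\Phi(1/r)$ with absolute constants \cite[Proposition III.1]{Be}.
\item $\log\Phi(\lambda)=\text{const}+\int_0^\infty\E[e^{-t}-e^{\lambda Y_t};\,Y_t\le0]\,\frac{dt}t$ \cite[Corollary VI.10]{Be}.
\item If $T$ is the first passage time of $Y$ below $-r$, then $\PP(Y_T<-2r)=\int_{[0,r]}\bar\Pi(2r-s)\,V(ds)$ \cite[Proposition III.2]{Be}.
\item If $s>0$ and $\tau$ is the exit time of $s+Y$ from $(0,\infty)$, then $\E[V(s+Y_t);\,\tau>t]=V(s)$; see \cite{Si} and \cite[Lemma 1]{CD}.
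\end{enumerate}

The two bounds on $Y_t$ from the beginning of the proof, together with scaling, give
\[\int_0^\infty\Big|\E[e^{Y_t/r};\,Y_t<0]-1_{\{t<r^\alpha\}}\PP(Y_t<0)\Big|\,\frac{dt}t\le C,\qquad r>0.\]
Define $v_e(r)$ by \eqref{def-v} for all $r>0$. Then (a) and (b) show that $V_e\asymp v_e$ on $(0,\infty)$, which proves (ii). By \eqref{sign}, we also get (iii) with the exponents $c\alpha$ and $(1-c)\alpha$. In particular $V(0+)=0$, so $V$ is continuous by subadditivity.

We still have to show that the upper exponent can be taken smaller than $1$. The mean exit time of $Y$ from $(-r,r)$ is at least $cr^\alpha$, by Lemma~\ref{basic}(i). So, with probability at least $c$, $Y$ leaves this interval by a jump $\le-4r$. Hence (c) gives $\bar\Pi(r)V(r)\ge c$. By (a), the function $J(r):=r\Phi(1/r)=\mathsf d+\int_0^\infty e^{-s/r}\bar\Pi(s)\,ds$ satisfies
\[J(2r)-J(r)\ge cr\bar\Pi(r)\ge cr/V(r)\ge cJ(r).\]
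Since $V(r)\asymp r/J(r)$, we obtain $V(R)/V(r)\le C(R/r)^{1-c'}$ for some $c'>0$. This proves (iii).

Finally, by (d) and the strong Markov property,
\[0\le\E V(s+Y_t)-V(s)\le\PP(\tau\le t)\sup_{t'\le t}\E V(Y_{t'})=o(t)\]
locally uniformly in $s>0$. For $\zeta\in C_c^\infty(\R^d)$ we have $t^{-1}(P_t^*\zeta-\zeta)=t^{-1}\int_0^tP_{t'}^*A^*\zeta\,dt'\to A^*\zeta$ in $L^1(\br{x}^{\gamma_1}dx)$, because $\gamma_1<\alpha$. These two facts prove (i).
\end{proof}

\end{document}
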